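# Tracy–Widom fluctuations and the directed landscape in first-passage percolation near the percolation cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider undirected first-passage percolation on the square lattice with i.i.d. weights whose minimum value percolates in the oriented sense. For a class of fixed weight laws that includes all such two-valued laws and the chemical distance, we prove GUE Tracy–Widom fluctuations and convergence to the directed landscape, in a polynomial range of directions approaching the edge of the percolation cone. For every such law, with no further assumption, we find the curvature of the limit shape at the end of its flat edge. This also determines the singularity discovered by Yukich and Zhang.

## 1. Introduction

### 1.1 The model

Following Yukich and Zhang [YZ], we rotate the square lattice. Let $\mathbb L=\{(x,t)\in\mathbb Z^2: x+t\text{ even}\}$, with undirected edges between $(x,t)$ and $(x\pm1,t+1)$. *Level* $t$ is the set of vertices with second coordinate $t$, and *layer* $t$ is the set of edges between levels $t$ and $t+1$. Intervals on a level contain only lattice points. A real point $(x,t)$ is rounded to a nearest vertex of level $\lfloor t\rfloor$.

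The edges carry i.i.d. weights $\omega_e\in[a,\infty]$. Throughout we assume
$$a>0,\qquad p:=P(\omega_e=a)\in(\vec p_c,1),$$
where $\vec p_c$ is the threshold of oriented bond percolation. Edges of weight $a$ are *open*. An *open path* is an upward path of open edges.

Let $r_t$ be the rightmost point of level $t$ reached by an open path from $(-\infty,0]\times\{0\}$. There are constants $\alpha=\alpha(p)\in(0,1)$ and $\sigma=\sigma(p)>0$ with $(r_t-\alpha t)/\sqrt t\Rightarrow N(0,\sigma^2)$ [D, K].

The passage time $T(u,v)$ is the least total weight of a path, oriented or not, from $u$ to $v$. If the weights are unbounded, we use the standard regularization: each endpoint $v$ is first moved to the nearest vertex $\tilde v$ of the infinite unoriented open cluster, with translation-invariant tie-breaking. If they are bounded, set $\tilde v=v$. Then $T$ is a stationary pseudometric, and for all $\nu\ge1$,
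$$\|T(u,v)\|_\nu\le C_\nu|u-v|\qquad(u,v\in\mathbb L);\tag{1}$$
see [AP, CT]. For finite weights the regularization changes $T$ by a tight amount.

The time constant $\mu(v)=\lim_n T(0,nv)/n$ is a norm, and $\mu(v)\le ET(0,v)$ for $v\in\mathbb L$. Put
$$\psi(\varepsilon)=\mu(\alpha+\varepsilon,1)-a .$$

### 1.2 Previous results

**The flat edge.** Durrett and Liggett [DL] showed that $\mu(x,1)=a$ for $|x|\le\alpha$. These directions form the percolation cone. Marchand [M] proved that $\psi(\varepsilon)>0$ for $\varepsilon>0$, and Auffinger and Damron [AD] proved that $\psi(\varepsilon)=o(\varepsilon)$.

For two-valued weights, Yukich and Zhang studied $f_{p_0}(p)=\mu_p(\alpha(p_0),1)$, which equals $a$ for $p\ge p_0$. They proved
$$f_{p_0}(p)\ge a+c(p_0-p)^2/|\log(p_0-p)|$$
as $p\uparrow p_0$, so $f_{p_0}$ is not three times differentiable at $p_0$. They asked whether the exponent 2 can be lowered to 1, and how the shape behaves at the end of its flat edge.

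**Fluctuations.** Outside the cone, the model is conjectured to lie in the KPZ class, with Tracy–Widom fluctuations and the directed landscape [DOV] as scaling limit; see [ADH, DZ]. The classical variance bounds at distance $n$ are $O(n/\log n)$ [BKS, DHS] and $\Omega(\log n)$ [NP, AD]. For recent progress on shape regularity and variance, see [O, AB, JRS].

Tracy–Widom limits are known for solvable directed models, and for directed models with general weights near a coordinate axis [BM, BS]. The transition at a flat edge has been analysed in solvable directed models [VV, R, RVV]. To our knowledge, no Tracy–Widom limit was known for undirected i.i.d. first-passage percolation on the square lattice, for any fixed weight law and any sequence of endpoints.

### 1.3 New results

Let $b=\inf\{u:P(a<\omega_e\le u)>0\}\in[a,\infty]$ and
$$\kappa=\min(b-a,\,2a).$$
The fluctuation theorem assumes:

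**(G)** Either $b\ge3a$, or $b>a$ and $P(\omega_e=b)>0$.

This holds for all finitely supported laws. It includes the two-valued laws of [YZ] and the chemical distance, where $\omega_e\in\{1,\infty\}$.

Given $n$ and $\varepsilon>0$, define
$$k=\frac{\varepsilon^2n}{4\sigma^2},\qquad [x,s]=\big((\alpha+\varepsilon)ns+\varepsilon nk^{-1/3}x,\ ns\big),$$
$$\mathcal L_n(x,s;y,t)=k^{-1/3}\Big(k(t-s)+2k^{2/3}(y-x)-\frac{T([x,s],[y,t])-an(t-s)}{\kappa}\Big).$$
Let $\mathcal L$ be the directed landscape, a random continuous function on $\mathbb R^4_\uparrow=\{(x,s;y,t):s<t\}$.

**Theorem 1.** *Assume (G). Let $\varepsilon=\varepsilon_n$ satisfy $\varepsilon\sqrt n\to\infty$ and $\varepsilon\le n^{-2/7}(\log n)^{-2}$.*

*(i) In distribution, and with convergence of all moments,*
$$\frac{an+\kappa k-T\big(0,((\alpha+\varepsilon)n,n)\big)}{\kappa k^{1/3}}\longrightarrow \mathrm{TW}_{\rm GUE}.$$
*In particular, the variance is asymptotic to $\kappa^2(\varepsilon/2\sigma)^{4/3}n^{2/3}\operatorname{Var}(\mathrm{TW}_{\rm GUE})$.*

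*(ii) $\mathcal L_n\to\mathcal L$ in finite-dimensional distributions.*

*(iii) Suppose also that $\varepsilon\ge n^{-1/2+\theta}$ for some $\theta>0$. Then there is a coupling in which $\mathcal L_n\to\mathcal L$ in probability, uniformly on compact subsets of $\mathbb R^4_\uparrow$. If the weights are bounded or lie in $\{a,\infty\}$, geodesics converge too. That is, for fixed $(u;v)\in\mathbb R^4_\uparrow$, any geodesic from $[u]$ to $[v]$, pulled back by the map $[\,\cdot\,]$, converges in probability in Hausdorff distance to the geodesic of $\mathcal L$ from $u$ to $v$.*

The next theorem does not need (G). For $h>0$ let
$$q(h)=\min\big(2a,\ \inf\{u:P(a<\omega_e\le a+u)\ge h\}\big).$$

**Theorem 2.** *(i) As $\varepsilon\downarrow0$, we have $\psi(\varepsilon)/\varepsilon^2\to\kappa/(4\sigma^2)$. Under (G),*
$$\psi(\varepsilon)=\frac{\kappa\,\varepsilon^2}{4\sigma^2}+O\big(\varepsilon^3\log^4(1/\varepsilon)\big).$$

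*(ii) There are $c,C>0$ such that, for small $\varepsilon>0$,*
$$c\,\varepsilon^2q(c\varepsilon)\le\psi(\varepsilon)\le C\varepsilon^2q(C\varepsilon).$$

So the shape leaves its flat edge quadratically exactly when $a$ is isolated in the support. If $P(a<\omega_e\le a+u)\asymp u^\beta$ as $u\downarrow0$, the exponent is $2+1/\beta$.

**Corollary 3.** *For weights in $\{a,b\}$ with $b<\infty$, the function $\alpha$ is smooth on $(\vec p_c,1)$ with $\alpha'\ge2$, and as $p\uparrow p_0$,*
$$f_{p_0}(p)=a+\Big(\frac{\kappa\,\alpha'(p_0)^2}{4\sigma(p_0)^2}+o(1)\Big)(p_0-p)^2 .$$
*Hence $f_{p_0}$ is differentiable but not twice differentiable at $p_0$, and the exponent 2 cannot be lowered.*

In Theorem 1 the weight law is fixed, but the direction depends on $n$. We do not prove the KPZ conjecture in a fixed direction. The exponent $2/7$ corresponds to $k=n^{3/7}$, the threshold in [BM]. At that scale a cubic term in $\psi$ would be as large as the fluctuations.

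### 1.4 Method

A path leaving the cone must pay for defects: closed edges or backward steps. We show that the rightmost points reachable with $0,1,2,\dots$ defects behave like independent Brownian motions, each reflected off the previous one. The error is $O(\log^4n)$ per defect.

The reflection picture is due to Vető and Virág [VV] for coalescing random walks, where it is exact. Sarkar and Sun [SaS] used the fact that right edges in oriented percolation evolve independently until they come close; see also [ScS]. Comparison with Brownian last passage by strong approximation follows [BM, BS].

The new step is to control the periods when frontiers are close and interact. We show that one defect gains order $\sqrt m$ in time $m$. For $m$ of order $\log^2n$, this gain exceeds the coupling errors made during an interaction, so those errors do not accumulate.

## 2. Reduction to counting defects

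Constants $c,C$ may change from line to line. A *percolation point* is the start of an infinite open path. We use three standard facts, whose constants are locally uniform in $p\in(\vec p_c,1)$.

**(P1)** [D, §§10–12] Each of the following events has probability at most $Ce^{-ct}$:

- an open path leads from $0$ to level $t$, but $0$ is not a percolation point;
- a given set of $t$ consecutive vertices on a level contains no percolation point;
- $r_t\le\alpha t/2$.

In particular $\|r_t\|_2\le Ct$.

**(P2)** [D, §3] We have $Er_t\ge\alpha t$ and $Er_t/t\to\alpha$. Also $\alpha(p')-\alpha(p)\ge2(p'-p)$ for $p'>p$.

**(P3)** [K]; see also [SaS, YZ]. Let $t_0<t_1<\cdots$ be the times at which $(r_t,t)$ is a percolation point. The pairs $(X_i,\tau_i)=(r_{t_i}-r_{t_{i-1}},\,t_i-t_{i-1})$ are i.i.d., and $t_0$ and $\tau_i$ have exponential tails. Moreover $|r_t-r_{t_i}|\le t-t_i$ for $t\ge t_i$, and
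$$\alpha=EX_1/E\tau_1,\qquad \sigma^2=E(X_1-\alpha\tau_1)^2/E\tau_1 .$$

Fix one of the following two *defect rules*. Each has a cost $\kappa'$ and a density $\rho>0$.

- **Rule I.** A defect is a step $(x,t)\to(x+1,t+1)$ along an edge with $a<\omega_e\le a+\kappa'$. Here $\rho=P(a<\omega_e\le a+\kappa')$.
- **Rule II.** A defect is a step $(x,t)\to(x+3,t+1)$ along the zigzag $(x,t),(x+1,t+1),(x+2,t),(x+3,t+1)$, with all three edges open. Here $\kappa'=2a$ and $\rho=p^3$.

In both cases a defect uses a single layer and has weight at most $a+\kappa'$. Under (G) we choose a rule with $\kappa'=\kappa$. In general $\kappa'$ can be chosen arbitrarily close to $\kappa$.

A *route* is a sequence of upward open steps and defects. We write $\gamma(i)$ for the position of a route $\gamma$ on level $i$.

**Crossing property.** Let $\gamma$ be a route and $\pi$ an open path, with $\gamma(s)\le\pi(s)$ and $\gamma(t)\ge\pi(t)$ for some $s\le t$. Then there are routes from $\pi(s)$ to $\gamma(t)$, and from $\gamma(s)$ to $\pi(t)$, whose defects are among those of $\gamma$.

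Indeed, if $\gamma(i)=\pi(i)$ for some $i$, switch there. Otherwise $\gamma(i)<\pi(i)$ and $\gamma(i+1)>\pi(i+1)$ for some $i$. This forces a zigzag of $\gamma$ whose middle edge belongs to $\pi$, and its two outer edges provide the switches.

For $u=(x,s)$ and $v=(y,t)$ with $s<t$, we define two counts.

- $N^+(u,v)$ is the least number of defects on a route from $(-\infty,x]\times\{s\}$ to $[y,\infty)\times\{t\}$. It is $\infty$ if there is no such route.
- $N^-(u,v)$ is the least price of a *chain*, meaning an arbitrary sequence of vertices $(y_i,i)_{s\le i\le t}$ with $y_s\le x$ and $y_t\ge y$. A step along an open edge has price $0$. Any other step has price $\max\{1,(y_{i+1}-y_i-1)/2\}$.

Defects have price 1, so $N^-\le N^+$. The count $N^-(u,v)$ depends only on layers $s,\dots,t-1$, and changing one layer changes it by at most 1.

**Lemma 4.** *If $\alpha(t-s)/2\le y-x\le2(t-s)$, there is a random variable $\Delta$, with $\|\Delta\|_\nu\le C_\nu$ for every $\nu$, such that*
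$$\kappa N^-(u,v)-\Delta\le T(u,v)-a(t-s)\le\kappa'N^+(u,v)+\Delta .$$

*Proof.* For the lower bound, reduce every weight above $a$ to $a+\kappa$. In the resulting metric, moving the endpoints from $\tilde u,\tilde v$ to $u,v$ costs at most $C(|u-\tilde u|+|v-\tilde v|)$. This has an exponential tail by (P1).

Cut a path from $u$ to $v$ at its first visits to levels $s+1,\dots,t-1$. A piece with $i$ downward steps has $2i+1$ edges. It therefore moves at most $2i+1$ to the right and weighs at least $a+2ai$. Unless it is a single open edge, it weighs at least $a+\kappa\max(1,i)$. So the path weighs at least $a(t-s)$ plus $\kappa$ times the price of the chain of cut points.

For the upper bound, let $u'$ be the first percolation point weakly to the right of $u$. Let $v'$ be the first vertex weakly to the left of $v$ that starts an infinite downward path of open edges. Both lie in the infinite cluster. Let $w$ be the largest even integer not exceeding $\alpha(t-s)/2$.

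By (P1), outside an event of probability $Ce^{-c(t-s)}$, we have $|u'-u|\le w$, and an open path leads from $[x+w,\infty)\times\{s\}$ to $(-\infty,x]\times\{t\}$. By crossing, an open path then leads from $u'$ to $(-\infty,x]\times\{t\}$. Symmetrically, outside an event of the same probability, an open path leads from $[y,\infty)\times\{s\}$ to $v'$.

Cross an optimal route with these two paths in turn. This gives a route from $u'$ to $v'$ with at most $N^+(u,v)$ defects. The error in the upper bound is thus at most
$$T(u,u')+T(v,v')+T(u,v)\mathbf 1_{\rm exceptional}.$$
Its moments are bounded by (1), (P1) and Cauchy–Schwarz. ∎

## 3. The gain from one defect

**Lemma 5.** *Let $1\le m\le n$. Let $S$ be a subset of level 0 that is bounded above. Let $r_n^S$ be the rightmost point of level $n$ reached from $S$ by an open path, and assume it is integrable. Let $\hat r$ be the corresponding point when one defect is allowed in layers $0,\dots,m-1$. Then*
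$$E(\hat r-r^S_n)\ge c\min(\rho m,\sqrt m),$$
*where $c>0$ depends only on $p$.*

*Proof.* For a subset $A$ of level $t$, let $\Phi_tA$ be the set reached from $A$ in one open step. Let $H_t(A)$ be the expected rightmost point of level $n$ reached from $A$ by open paths. Then $H_t(A)=EH_{t+1}(\Phi_tA)$. We use Durrett's inequality [D, §3]:
$$H_t(A\cup\{x\})\ge H_t(A)+2\qquad\text{if }x>\max A.\tag{2}$$
It holds because the gain from adding $x$ is smallest when $A=(-\infty,x-2]$. In that case its mean is 2 by translation invariance.

Start two sets $\zeta^0_0=\zeta^1_0=S$ and evolve both by $\Phi_t$, with one modification. Let $E_t=\{\max\zeta^0_t=\max\zeta^1_t\}$. If $t<m$, the event $E_t$ occurs, and the defect from this common maximum is available, add its endpoint to $\zeta^1_{t+1}$. Every point of $\zeta^1_t$ is then reached with at most one defect.

The process $G_t=H_t(\zeta^1_t)-H_t(\zeta^0_t)$ is a nonnegative submartingale with $G_0=0$, and $g:=EG_m\le E(\hat r-r_n^S)$. An added point lies strictly to the right of $\Phi_t\zeta^1_t$. So (2) gives
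$$g\ge2\rho\sum_{t<m}P(E_t).\tag{3}$$

On $E_t^c$, let $e$ be the up-right edge from $\max\zeta_t^1$. It does not affect $\zeta^0_{t+1}$. Condition on the earlier layers and on the other edges of layer $t$. By (2), $G_{t+1}$ takes a value $g_0$ if $e$ is closed and a value $g_1\ge g_0+2$ if $e$ is open. By Markov's inequality,
$$P(E_t^c,\ g_1>\sqrt m)\le P(G_{t+1}>\sqrt m)/p\le g/(p\sqrt m).$$

Let $\phi(z)=z^2$ on $[0,\sqrt m]$ and $\phi(z)=2\sqrt m\,z-m$ for larger $z$. This function is convex and increasing. When $g_1\le\sqrt m$, averaging over $e$ gains at least $4p(1-p)$ in Jensen's inequality. Hence
$$E\phi(G_{t+1})-E\phi(G_t)\ge4p(1-p)\Big(P(E_t^c)-\frac g{p\sqrt m}\Big).$$
Summing over $t<m$ and using $E\phi(G_m)\le2\sqrt m\,g$ gives $\sum_{t<m}P(E_t^c)\le Cg\sqrt m$. Together with (3), this yields $m\le g/(2\rho)+Cg\sqrt m$. ∎

## 4. A single right edge

A *noise* $\eta$ assigns i.i.d. states, open with probability $p$, to the upward edges from $0,-2,-4,\dots$. For a set $A$ that is bounded above, translate the noise so that $0$ sits at $\max A$. Let $\Psi(A,\eta)$ be the set then reached from $A$ in one open step, with $\Psi(\varnothing,\eta)=\varnothing$.

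Given independent noises $\eta_0,\eta_1,\dots$, put
$$S_0=\{0,-2,-4,\dots\},\qquad S_{t+1}=\Psi(S_t,\eta_t),\qquad W_t=\max S_t .$$
The process $W$ has the law of $r$. For each $u\ge0$, define a test cluster by $A^u_u=\{0\}$ and $A^u_{t+1}=\Psi(A^u_t,\eta_t)$.

**Lemma 6.** *(a) If $A^u_{t+1}\ne\varnothing$, then $W_v-W_u=\max A^u_v$ for $u\le v\le t+1$.*

*(b) For $t\ge\ell-1$, with probability at least $1-Ce^{-c\ell}$ there is $u\in(t-\ell,t]$ with $A^u_{t+1}\neq\varnothing$.*

*Proof.* (a) Use induction on $v$. If the maxima agree up to level $v$, then $S$ and $W_u+A^u$ use the same edges up to level $v+1$. The latter is the cluster of the rightmost point of $S_u$, and it is still alive. By crossing, the maxima agree on level $v+1$.

(b) Start a test cluster at time $t-\ell+1$, and start a new one whenever the current one dies. The lifetimes are independent copies of the lifetime $\tau$ of the cluster of the origin. Since $P(\tau=\infty)>0$, (P1) gives $E[e^{c\tau};\tau<\infty]\le1-c$ for small $c$.

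If the conclusion fails, an initial run of lifetimes sums to $\ell$. This has probability at most $e^{-c\ell}\sum_{i\ge1}(1-c)^i$. ∎

The next lemma is a strong approximation of a standard kind; compare [MR]. We include a proof because we need uniformity in $p$.

**Lemma 7.** *For each $K$ there is $C$, locally uniform in $p$, such that for every $n\ge2$ one can couple $r$ with a standard Brownian motion $B$ so that*
$$P\Big(\sup_{0\le t\le n}|r_{\lfloor t\rfloor}-\alpha t-\sigma B(t)|>C\log n\Big)\le n^{-K}.$$

*Proof.* We use Zaitsev's theorem [Z]. Consider a planar random walk whose steps have exponential tails and nondegenerate covariance. For $n$ steps it can be coupled within $C\log n$ of the Gaussian walk with the same mean and covariance, outside probability $n^{-K}$. The constant depends only on $K$, the tail bound, and a lower bound on the covariance.

Put $Y_i=X_i-\alpha\tau_i$ and $\bar\tau=E\tau_1$. The pair $(X_1,\tau_1)$ takes each of the values $(1,1),(-1,1),(-2,2)$ with probability locally bounded below. So the theorem applies to $(Y_i,\tau_i)$, locally uniformly in $p$.

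By Cauchy–Schwarz there are $\beta_1,\beta_2$ with
$$\sigma\beta_1\bar\tau=\operatorname{Cov}(Y_1,\tau_1),\qquad(\beta_1^2+\beta_2^2)\bar\tau=\operatorname{Var}\tau_1 .$$
Take independent Brownian motions $B,B'$, and let $s_i$ be the first time that $s-\beta_1B(s)-\beta_2B'(s)=i\bar\tau$. Then $(\sigma B(s_i),s_i)$ is a random walk whose steps have exponential tails. By Wald's identities, these steps have the mean and covariance of $(Y_1,\tau_1)$.

Couple both walks to the same Gaussian walk. Outside probability $n^{-K}/2$, for all $i\le n$,
$$|t_i-s_i|+|r_{t_i}-\alpha t_i-\sigma B(s_i)|\le C\log n .$$
Here the initial segment up to $t_0$ is controlled by (P1) and (P3). Outside a further probability $n^{-K}/2$, all the $\tau_i$ with $i\le n$ are $O(\log n)$, and so is the oscillation of $B$ on every interval of length $O(\log n)$ meeting $[0,n]$. The bound $|r_t-r_{t_i}|\le t-t_i$ finishes the proof. ∎

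## 5. Coupling with Brownian last passage

For independent standard Brownian motions $B_0,B_1,\dots$, define
$$D_0=B_0,\qquad D_j(t)=\max_{0\le s\le t}\big(D_{j-1}(s)+B_j(t)-B_j(s)\big).\tag{4}$$
This is Brownian last passage percolation across $j+1$ lines.

**Proposition 8.** *Fix $K$. There is $C$ such that the following holds for large $n$, with $\Lambda=C\log^4n$. The weights can be coupled with two copies $D^+,D^-$ of $D$ so that, with probability at least $1-n^{-K}$, for all $0\le j\le n$ and all $v=(y,t)\in\mathbb L$ with $1\le t\le n$,*
$$y\le\alpha t+\sigma D^+_j(t)-(j+1)\Lambda\ \Longrightarrow\ N^+(0,v)\le j,\tag{5}$$
$$N^-(0,v)\le j\ \Longrightarrow\ y\le\alpha t+\sigma D^-_j(t)+(j+1)\Lambda .\tag{6}$$
*The constants are uniform for $p$ in a compact subset of $(\vec p_c,1)$ and $\rho$ bounded below.*

*Proof.* Let $\ell=\lceil K_1\log n\rceil$ and $m=K_2\ell^2$, for large integers $K_1,K_2$. We will discard $O(n^3)$ events, each of probability at most $Ce^{-c\ell}$. Their total probability is below $n^{-K}/2$ when $K_1$ is large.

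**Step 1. Two systems of frontiers.** Each system consists of subsets $\xi^j_t$ of level $t$, for $0\le j\le n$. We write $R^j_t=\max\xi^j_t$ and $R^{-1}_t=-\infty$.

The *upper system* is
$$\xi^j_0=(-\infty,2j],\qquad\xi^j_{t+1}=\Phi_t\xi^j_t\cup(-\infty,R^{j-1}_t+3].$$
It satisfies $R^j_t\ge R^{j-1}_t+2$. Indeed, if this holds at time $t$ for all $j$, then $R^{j-1}_{t+1}\le R^{j-1}_t+1\le R^j_{t+1}-2$.

It follows by induction on $t$ that every chain from $(-\infty,0]\times\{0\}$ of price at most $j$ ends in $\xi^j_t$. For the induction step, a last step of price $i\ge1$ lands at most at $R^{j-i}_t+1+2i\le R^{j-1}_t+3$. So $N^-(0,(y,t))\le j$ implies $y\le R^j_t$.

In the *lower system*, $\xi^j_t$ is the set of endpoints of routes from $(-\infty,0]\times\{0\}$ with at most $j$ defects, each immediately preceded by $\ell$ open steps. Here $y\le R^j_t$ implies $N^+(0,(y,t))\le j$.

In both systems, $\xi^j_t$ is determined by the layers below level $t$, the frontier $R^j_t$ is nondecreasing in $j$, and
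$$\Phi_t\xi^j_t\subset\xi^j_{t+1}\subset\Phi_t\xi^j_t\cup(-\infty,R^{j-1}_t+3].\tag{7}$$
We carry out Steps 2 and 3 separately for each system.

**Step 2. Independent driving processes.** For $j\ge1$, line $j$ starts an *episode* at time $s$ if it is not already in one and $R^j_s-R^{j-1}_s\le4\ell$. The episode occupies the times $[s,s+\ell+m)$. At all other times the line is *free*. Line 0 is always free, and every other line starts an episode at time 0.

Take independent auxiliary noises indexed by $(j,t)$. Let $\mathcal F_t$ be generated by the layers and auxiliary noises with time index less than $t$. Define $\eta^j_t$ to be the auxiliary noise, with one change. If line $j$ is free at time $t$, overwrite the entries at $0,-2,\dots,-4\ell$ by the true states of the upward edges from $R^j_t,R^j_t-2,\dots,R^j_t-4\ell$.

These windows are $\mathcal F_t$-measurable. They are disjoint, because the window of a free line $j$ lies strictly to the right of $R^{j-1}_t$. Given $\mathcal F_t$, the $\eta^j_t$ are therefore independent noises. So the whole array $(\eta^j_t)$ is i.i.d. The processes $W^0,\dots,W^n$ that it drives, as in Section 4, are **independent** copies of $r$.

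**Step 3. A free line follows its driver.** Discard the failures of Lemma 6(b) for all $j,t\le n$. We claim that
$$R^j_{t+1}-R^j_t=W^j_{t+1}-W^j_t\quad\text{if $t\ge\ell-1$ and line $j$ is free throughout }(t-\ell,t].\tag{8}$$

Take $u$ from Lemma 6(b) for the noises of line $j$. Let $F_v$ be the set on level $v$ reached by true open paths from $(R^j_u,u)$. We show by induction on $v\in[u,t+1]$ that
$$F_v=R^j_u+A^u_v,\qquad R^j_v=\max F_v .$$

Suppose this holds up to $v\le t$. The set $F_v$ has diameter at most $2\ell$, so it lies in the window. Hence $F_{v+1}=R^j_u+A^u_{v+1}\ne\varnothing$.

By (7), each point of $\xi^j_{v+1}$ ends an open path that starts either in $\xi^j_u$ or at a point added on some level $w+1$, with $u\le w\le v$. An added point lies at most at
$$R^{j-1}_w+3<R^j_w-4\ell+3\le R^j_u-\ell .$$
In both cases the path starts weakly to the left of an open path from $(R^j_u,u)$ to level $v+1$. Crossing gives $R^j_{v+1}=\max F_{v+1}$. This completes the induction, and Lemma 6(a) gives (8).

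**Step 4. Percolation points near the frontiers.** By (P1), we may assume that $[-2\ell,0]\times\{0\}$ contains a percolation point. We may also assume that every vertex of $[-10n,10n]\times[0,n]$ that starts an open path of $\ell$ steps is a percolation point. We claim that in the lower system,
$$\xi^j_t\text{ contains a percolation point in }[R^j_t-6\ell,R^j_t]\qquad(j,t\le n).\tag{9}$$

For $t<\ell$ no defect has been used, so $R^j_t\le t$, and (9) follows from the first assumption.

For $t\ge\ell$, note that $-n-2\ell\le R^j_t\le3n$, and take a route of the lower system ending at $R^j_t$. Either its last $\ell$ steps are open, or they contain exactly one defect, which is preceded by $\ell$ open steps. So the route visits a percolation point at a level at least $t-2\ell$, and afterwards advances by at most $2\ell+2$. An infinite open path from that point retreats by at most $2\ell$ up to level $t$. This proves (9).

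From (9) we obtain
$$R^j_t-R^j_s\ge-(t-s)-6\ell\qquad(s\le t\le n).\tag{10}$$
Each $W^j$, for either system, has the law of $R^0=r$. So we may assume that all the $W^j$ satisfy (10) too. In both systems, (8) and (10) give $|R^0_t-W^0_t|\le C\ell$.

**Step 5. Upper recursion.** Consider the upper system, with $j\ge1$ and $t\le n$. Let $s\le t$ be the latest start of an episode of line $j$. By (8), the increments of $R^j$ and $W^j$ agree from time $s+2\ell+m$ until time $t$. Before that, $R^j$ advances by at most 3 per step and $W^j$ obeys (10). Since $R^j_s\le R^{j-1}_s+4\ell$,
$$R^j_t\le\max_{s\le t}\big(R^{j-1}_s+W^j_t-W^j_s\big)+Cm.\tag{11}$$

**Step 6. Lower recursion.** Consider the lower system, fix $j\ge1$, and put $Z=R^j-W^j$. We show that $Z$ never decreases by more than $C\ell^4$.

Suppose the $i$th episode starts at time $s$, and put $x_0=R^j_s-11\ell$. Let $x_0+U_i'$ be the rightmost point of level $s+\ell+m$ reached from $(-\infty,x_0]\times\{s+\ell\}$ with at most one defect. Define
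$$U_i=\max(U_i',-m),\qquad V_i=W^j_{s+\ell+m}-W^j_s,\qquad J_i=U_i-V_i-19\ell .$$
Set $J_i=0$ if there is no $i$th episode.

If $s\le n$, then by (9) the set $\xi^{j-1}_s$ contains a percolation point at or to the right of $R^j_s-10\ell$. An infinite open path $\pi$ from it satisfies $\pi(s+\ell)\ge x_0$ and $\pi(s+\ell+m)\ge x_0-m$.

If the route defining $U_i'$ ends to the right of $\pi$, the crossing property lets us switch to it from $\pi$. The resulting route uses at most one new defect, and that defect is preceded by $\ell$ open steps. In all cases $R^j_{s+\ell+m}\ge x_0+U_i$, which means
$$Z_{s+\ell+m}-Z_s\ge J_i+8\ell.\tag{12}$$

Now condition on $\mathcal F_s$. The variable $U_i$ depends on the true layers and has a fixed law. The variable $V_i$ depends only on auxiliary noises, so it is conditionally independent of $U_i$. It is the displacement of a right edge started from a subset of a half-line, so it is stochastically at most $r_{m+\ell}\le r_m+\ell$.

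Thus, conditionally, $J_i$ stochastically dominates
$$J=U-r'_m-20\ell,$$
where $U$ has the law of $U_i$ and $r'_m$ is an independent copy of $r_m$. By Lemma 5, for $K_2$ large,
$$EJ\ge c\sqrt m,\qquad J\ge-3m,\qquad EJ^2\le Cm^2 .$$
Since $e^{-z}\le1-z+z^2$ for $z\ge-1$, we get $Ee^{-\beta J}\le1$ for $\beta=c'm^{-3/2}$ with $c'$ small.

Each $J_i$ is determined by the time the next episode starts. Successive conditioning and Markov's inequality therefore give
$$P\Big(\sum_{i=i_1}^{i_2}J_i\le-\ell/\beta\Big)\le e^{-\ell}.$$
Discard these events for all $j,i_1,i_2\le n$. Note that $\ell/\beta\le C\ell^4$.

Split any interval $[s,t]\subset[0,n]$ into complete episodes, free intervals, and at most two partial episodes. By (8), $Z$ changes during at most the first $\ell$ steps of a free interval. By (10) it loses at most $8\ell$ there, and the term $8\ell$ in (12) pays for all but one of these losses. A partial episode loses at most $Cm$, again by (10).

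Hence $Z_t-Z_s\ge-C\ell^4$. Since $R^j_s\ge R^{j-1}_s$,
$$R^j_t\ge\max_{s\le t}\big(R^{j-1}_s+W^j_t-W^j_s\big)-C\ell^4.\tag{13}$$

**Step 7. Conclusion.** For each system, use Lemma 7 with exponent $K+2$ to couple the independent processes $W^j$ to independent Brownian motions. Let $D^-$ and $D^+$ be the resulting last passage processes for the upper and lower system.

Compare (11) and (13) with (4). Each increase of $j$ adds an error of at most $C\ell^4$. So $R^j_t\le\alpha t+\sigma D^-_j(t)+(j+1)\Lambda$ in the upper system, and $R^j_t\ge\alpha t+\sigma D^+_j(t)-(j+1)\Lambda$ in the lower system. Step 1 now gives (5) and (6). ∎

## 6. Proof of Theorem 1

We use the following known results.

**(B1)** [B, GTW] The variable $D_{j-1}(t)$ has the law of $\sqrt t\,\lambda_j$, where $\lambda_j$ is the top eigenvalue of a $j\times j$ GUE matrix. By [LR] and Gaussian concentration,
$$P\big(|\lambda_j-2\sqrt j|\ge zj^{-1/6}\big)\le Ce^{-cz}\qquad(j\ge1,\ z\ge0).$$

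**(B2)** [DOV, Theorem 1.5] As $k\to\infty$, in law and locally uniformly in $y\in\mathbb R$ and $t>0$,
$$k^{1/6}\Big(D_{\lfloor kt\rfloor}(t+2k^{-1/3}y)-2\sqrt k\,t-2k^{1/6}y\Big)\to\mathcal L(0,0;y,t).$$
The landscape is invariant in law under spatial reflection, its one-point laws are continuous, and $\mathcal L(0,0;0,1)$ has law $\mathrm{TW}_{\rm GUE}$.

**(B3)** [DZ, Theorem 1.1] Let $\mathcal M$ be a random real function on the rational points of $\mathbb R^4_\uparrow$. Suppose that:

- $\mathcal M(u;w)+\mathcal M(w;v)\le\mathcal M(u;v)$;
- its increments $\mathcal M(\cdot,s_i;\cdot,s_{i+1})$ are independent for $s_1<s_2<\cdots$;
- for each fixed $u$, the process $\mathcal M(u;\cdot)$ has the law of $\mathcal L(u;\cdot)$.

Then $\mathcal M$ has the law of $\mathcal L$.

### 6.1 Moments

Let $v=((\alpha+\varepsilon)n,n)\in\mathbb L$, and write $N^\pm=N^\pm(0,v)$ and $\delta=\Lambda/(\sigma\sqrt n)$. Since $\varepsilon n=2\sigma\sqrt{nk}$, Proposition 8 gives, for $1\le j\le n$,
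$$\begin{aligned}P(N^+\ge j)&\le P(\lambda_j<2\sqrt k+j\delta)+n^{-K},\\ P(N^-<j)&\le P(\lambda_j\ge2\sqrt k-j\delta)+n^{-K}.\end{aligned}\tag{14}$$

**Lemma 9.** *Assume (G). If $n\ge2$, $k\ge1$ and $0<\varepsilon\le2n^{-2/7}(\log n)^{-2}$, then*
$$\|T(0,v)-an-\kappa k\|_\nu\le C_\nu k^{1/3}.$$

*Proof.* By (1) we may assume that $n$ is large. The hypothesis gives
$$k^{7/6}\delta\le C(\log n)^{-2/3}.\tag{15}$$

Let $1\le j\le\sqrt n$, and suppose $z:=|j-k|k^{-1/3}\ge1$. Then $j\delta\le|\sqrt j-\sqrt k|$. For $j\le2k$ this follows from (15), and for $j>2k$ it follows from $\sqrt j\,\delta\to0$. Also $j^{1/6}|\sqrt j-\sqrt k|\ge cz^{2/3}$.

By (B1), the first line of (14) for $j>k$, and the second for $j<k$, are at most $Ce^{-cz^{2/3}}+n^{-K}$. With $K$ large in terms of $\nu$, it follows that
$$\|(k-N^-)_+\|_\nu+\|(\min(N^+,\sqrt n)-k)_+\|_\nu\le C_\nu k^{1/3},$$
and that $P(N^+>\sqrt n)\le2n^{-K}$. Apply Lemma 4, using (1) and Cauchy–Schwarz on the event $N^+>\sqrt n$. ∎

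### 6.2 Finite-dimensional distributions

Define $\mathcal L_n^\pm$ like $\mathcal L_n$, with $N^\pm$ in place of $(T-an(t-s))/\kappa$. Then $\mathcal L_n^+\le\mathcal L_n^-$.

Fix $y,z\in\mathbb R$ and $t>0$, and put $j=\lfloor kt+2k^{2/3}y-k^{1/3}z\rfloor$. Then $\mathcal L_n^\pm(0,0;y,t)\ge z$ if and only if $N^\pm(0,[y,t])\le j$.

Apply Proposition 8 with horizon a fixed multiple of $n$. By (15), the hypothesis of (5) and the conclusion of (6) both take the form
$$n^{-1/2}D^\pm_j(\lfloor nt\rfloor)\ge2\sqrt k\,t+2k^{1/6}y+o(k^{-1/6}).\tag{16}$$

Now use Brownian scaling, and apply (B2) at the point
$$t'=j/k\to t,\qquad y'=\tfrac12k^{1/3}\big(\lfloor nt\rfloor/n-t'\big)\to-y .$$
In law, the left side of (16) equals
$$2\sqrt k\,t+2k^{1/6}y+k^{-1/6}\big(\mathcal L(0,0;-y,t)-z+o(1)\big).$$
This holds jointly for finitely many triples $(y_i,t_i,z_i)$. By reflection symmetry,
$$\begin{aligned}\limsup_n P\big(\mathcal L^-_n(0,0;y_i,t_i)\ge z_i\ \forall i\big)&\le P\big(\mathcal L(0,0;y_i,t_i)\ge z_i\ \forall i\big)\\&\le\liminf_n P\big(\mathcal L^+_n(0,0;y_i,t_i)\ge z_i\ \forall i\big).\end{aligned}$$

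Since $\mathcal L_n^+\le\mathcal L_n^-$, both $\mathcal L_n^\pm(0,0;\cdot)$ converge to $\mathcal L(0,0;\cdot)$ in finite-dimensional distributions. The same argument applies to any fixed starting point.

Ordered random variables with the same limit law differ by a quantity that tends to 0 in probability. Lemma 4 therefore shows that $\mathcal L_n-\mathcal L_n^-\to0$ in probability at each point of $\mathbb R^4_\uparrow$. Together with Lemma 9, this proves (i).

Consider a subsequential limit of $\mathcal L_n$ on the rational points. It inherits the reverse triangle inequality from $T$ and independent increments from $N^-$. We have just identified its law from each starting point. So (B3) proves (ii).

### 6.3 Uniform convergence

Now assume $\varepsilon\ge n^{-1/2+\theta}$, so that $k\ge cn^{2\theta}$. Suppose that
$$2/k\le h\le1/8,\qquad 2h\le t-s\le6h,\qquad|y-x|\le2h .$$
Apply Lemma 9 to the displacement $[y,t]-[x,s]$. Up to rounding, its parameters are
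$$n'=n(t-s),\qquad\varepsilon'=\varepsilon(1+O(k^{-1/3})),\qquad k'=k(t-s)+2k^{2/3}(y-x)+O(k^{1/3}h).$$
We obtain
$$\|\mathcal L_n(x,s;y,t)\|_\nu\le C_\nu h^{1/3}.\tag{17}$$

Let $u$ range over a bounded subset of $\mathbb R^2$. For dyadic $h$, let $u_h^\pm$ be a point of $h\mathbb Z^2$ nearest to $u\pm(0,4h)$. Let $h_*\in[2/k,4/k)$ be dyadic. Join $u$ to $u_h^+$ through $u^+_{h_*},u^+_{2h_*},\dots$. Every link satisfies (17) at its own scale.

At a scale $h'$ there are $O(h'^{-2})$ possible links between grid points. The maximum of $|\mathcal L_n|$ over them has mean at most $Ch'^{1/3-2/\nu}$.

The first link $(u;u^+_{h_*})$ corresponds to one of $O(n^4)$ pairs of lattice vertices, and that pair determines its value up to $O(k^{-1/3})$. The maximum over first links has mean at most $Cn^{4/\nu}k^{-1/3}$, which tends to 0 for large $\nu$.

The same estimates apply to $u_h^-$. The reverse triangle inequality for $\mathcal L_n$ holds for all triples of points, so uniformly in $u$,
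$$\mathcal L_n(u;u_h^+)\ge-\Xi_{n,h},\qquad\mathcal L_n(u_h^-;u)\ge-\Xi_{n,h},$$
where $\Xi_{n,h}\ge0$ and $\limsup_nE\,\Xi_{n,h}\le Ch^{1/4}$. Using the triangle inequality again,
$$\mathcal L_n(u_h^+;v_h^-)-2\Xi_{n,h}\le\mathcal L_n(u;v)\le\mathcal L_n(u_h^-;v_h^+)+2\Xi_{n,h}.$$

By (ii), we can couple so that $\mathcal L_n\to\mathcal L$ almost surely at all rational points. Let $n\to\infty$ and then $h\to0$. Continuity of $\mathcal L$ gives uniform convergence on compact sets, in probability.

### 6.4 Geodesics

Let $u=(x,s)$ and $v=(y,t)$, and let $\Gamma_n$ be the rescaled geodesic. By passing to subsequences, we may assume that the convergence above is almost sure, and that the endpoints of $\Gamma_n$ tend to $u$ and $v$.

Under our assumption on the weights, the regularization does not move the vertices of a geodesic. So every vertex $w_n$ of $\Gamma_n$ satisfies
$$\mathcal L_n(u;w_n)+\mathcal L_n(w_n;v)=\mathcal L_n(u;v).$$
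The geodesic has weight $an(t-s)+o(n)$, so it has $o(n)$ downward steps. Hence every finite limit point $w$ of such vertices has time in $[s,t]$.

Put $u^h=u-(0,h)$ and $v^h=v+(0,h)$. The triangle inequality and uniform convergence give
$$\mathcal L(u^h;w)+\mathcal L(w;v^h)\ge\mathcal L(u;v)+\mathcal L(u^h;u)+\mathcal L(v;v^h).$$

Let $h\downarrow0$. By [DOV, Corollary 10.7], $\mathcal L(x',s';y',t')+(y'-x')^2/(t'-s')\to0$ as $t'-s'\to0$, uniformly on bounded sets. So the last two terms vanish, and the left side tends to $-\infty$ if $w\notin\{u,v\}$ has time $s$ or $t$.

If $w$ has time in $(s,t)$, we get $\mathcal L(u;w)+\mathcal L(w;v)\ge\mathcal L(u;v)$. Then $w$ lies on the geodesic of $\mathcal L$ from $u$ to $v$, which is almost surely unique [DOV].

Thus every finite limit point lies on the graph of this continuous geodesic. The paths $\Gamma_n$ run from near $u$ to near $v$ in steps of size $o(1)$. They therefore stay bounded and converge to that graph in Hausdorff distance. ∎

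## 7. The limit shape

### 7.1 Proof of Theorem 2(i)

Take $n=\lceil\varepsilon^{-8}\rceil$, so that $\Lambda=O(\log^4(1/\varepsilon))$. Since $\mu$ is Lipschitz, we may change $\varepsilon$ by $O(1/n)$ so that $v=((\alpha+\varepsilon)n,n)\in\mathbb L$.

**Upper bound.** We have $\sqrt k\,\delta=\varepsilon\Lambda/(2\sigma^2)\to0$. Put
$$j=\lceil(\sqrt k+2k\delta)^2\rceil=k(1+O(\varepsilon\Lambda)).$$
Then $2\sqrt j-2\sqrt k-j\delta\ge2k\delta\ge c\varepsilon^{-2}$. By (14) and (B1), $P(N^+\ge j)\le2n^{-K}$. Lemma 4 and (1) give $ET(0,v)\le an+\kappa'j+C$. Since $\mu(v)\le ET(0,v)$,
$$\psi(\varepsilon)\le\frac{\kappa'\varepsilon^2}{4\sigma^2}+C\varepsilon^3\Lambda.\tag{18}$$

**Lower bound.** Put $d=\sigma\sqrt{n/k}=2\sigma^2/\varepsilon$. Then $\varepsilon n=2dk$, and $2\sigma\sqrt{nj}\le d(j+k)$ for all $j\ge0$.

Let $(y,n)\in\mathbb L$ be arbitrary, and write $N=N^-(0,(y,n))$. By (6) and (B1), with probability at least $1-n^{-2}$, if $N\le n$ then
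$$y-\alpha n\le(d+\Lambda)(N+1)+dk+\sigma\sqrt n\log^2n .$$
A step of a chain advances by at most 1 plus twice its price, so always $y\le n+2N$. This covers the case $N>n$. It also bounds the contribution of the exceptional event. Thus, for small $\varepsilon$ and **every** $y$,
$$EN^-(0,(y,n))\ge\frac{y-\alpha n-dk}{d+\Lambda}-\sqrt n.\tag{19}$$

Now take an optimal chain for $N^-(0,Mv)$, where $M$ is a large integer. Its price is at most $Mn$, because $\alpha+\varepsilon\le1$. Let $y_0=0$ and $y_M=M(\alpha+\varepsilon)n$, and for $0<i<M$ let $y_i$ be the position of the chain on level $in$. Then
$$N^-(0,Mv)\ge\sum_{i=1}^MN^-\big((y_{i-1},(i-1)n),(y_i,in)\big).\tag{20}$$

The total rightward movement is at most $3Mn$, so $\sum_i|y_i-y_{i-1}|\le6Mn$. The number of such sequences is at most $2^M\binom{6Mn+M}{M}\le(Cn)^M$.

For each fixed sequence, (19) shows that the sum in (20) has mean at least $M\big(dk/(d+\Lambda)-\sqrt n\big)$. The sum is a function of $Mn$ independent layers, each of which changes it by at most 1. By the bounded differences inequality, it falls more than $M\sqrt{n\log n}$ below its mean with probability at most $n^{-2M}$.

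A union bound shows that, with probability tending to 1 as $M\to\infty$,
$$\frac{N^-(0,Mv)}{Mn}\ge\frac{\varepsilon^2}{4\sigma^2}-C\varepsilon^3\Lambda.\tag{21}$$
This estimate concerns only the open edges, so we may use Rule II in proving it. Its constants are therefore locally uniform in $p$.

By Lemma 4, $\psi(\varepsilon)\ge\kappa\varepsilon^2/(4\sigma^2)-C\varepsilon^3\Lambda$. Under (G), take $\kappa'=\kappa$ in (18). In general, let $\varepsilon\downarrow0$ and then $\kappa'\downarrow\kappa$. ∎

### 7.2 Dependence on $p$

**Lemma 10.** *On $(\vec p_c,1)$, the function $\alpha$ is $C^\infty$ and $\sigma$ is continuous.*

For differentiability of $\alpha$, compare [ScS].

*Proof.* In the notation of Section 4, let
$$\alpha_\ell(p)=E\big[W_\ell-W_{\ell-1};\ A^u_\ell\ne\varnothing\text{ for some }0\le u<\ell\big].$$
By Lemma 6(a), the integrand depends on at most $2\ell^2$ noise entries. So $\alpha_\ell$ is a polynomial of degree at most $2\ell^2$.

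Lemma 6, shift invariance of the noises, and $\|r_\ell\|_2\le C\ell$ give, locally uniformly in $p$,
$$|\alpha_{\ell+1}-\alpha_\ell|+|\alpha_\ell-E(r_\ell-r_{\ell-1})|\le Ce^{-c\ell}.$$
Hence $\alpha_\ell$ converges, and by (P2) the limit is $\alpha$. By Markov's inequality for polynomials, each derivative of $\alpha_{\ell+1}-\alpha_\ell$ is locally bounded by a power of $\ell$ times $Ce^{-c\ell}$. So $\alpha$ is smooth.

The function $p\mapsto E\min(1,|r_n-\alpha n|/\sqrt n)$ is continuous. By Lemma 7 it converges locally uniformly to $E\min(1,\sigma|B(1)|)$, which is a continuous and strictly increasing function of $\sigma$. So $\sigma$ is continuous. ∎

**Proof of Corollary 3.** For fixed $a<b<\infty$, the constants in (1), Lemma 4 and Proposition 8 are locally uniform in $p$. So is the error term in Theorem 2(i). Apply that theorem at parameter $p$ with $\varepsilon=\alpha(p_0)-\alpha(p)$, and use Lemma 10. This gives the expansion, and its coefficient is positive because $\alpha'\ge2$ by (P2).

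Since $f_{p_0}=a$ to the right of $p_0$, we have $f_{p_0}'(p_0)=0$, and $f_{p_0}$ has no two-sided second-order Taylor expansion at $p_0$. ∎

### 7.3 Proof of Theorem 2(ii)

**Lower bound.** We have $P(\omega_e<a+q(h))\le p+h$. So the weights dominate i.i.d. weights equal to $a$ with probability $p+h$ and to $a+q(h)$ otherwise.

By Lemma 10, $\alpha(p+h)\le\alpha(p)+\varepsilon/2$ when $h=c\varepsilon$ with $c$ small. Apply (21) at parameter $p+h$, together with the lower bound of Lemma 4 for the two-valued weights, whose value of $\kappa$ is $q(h)$. This gives $\psi(\varepsilon)\ge c\varepsilon^2q(c\varepsilon)$.

**Upper bound.** For small $h$ there is a defect rule with $\kappa'=q(h)$ and $\rho\ge h$. Use Rule I if $q(h)<2a$, and Rule II otherwise.

Put $m=\lceil h^{-2}\rceil$ and $n=Mm$, and divide the layers into $M$ blocks of length $m$. Let $\hat r_i$ be the rightmost point of level $n$ reached from $(-\infty,0]\times\{0\}$ with at most one defect in each of the first $i$ blocks and none later.

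Condition on the first $i$ blocks, and apply Lemma 5 to the set reached on level $im$. This gives $E\hat r_{i+1}-E\hat r_i\ge c\sqrt m$. By (P2),
$$E\hat r_M\ge(\alpha+2c_1h)n$$
for some $c_1=c_1(p)>0$.

Since $\hat r_M\le3n$, the event $\hat r_M\ge(\alpha+c_1h)n$ has probability at least $c_1h/3$, for every $M$. On this event, $N^+(0,v)\le M$ for a vertex $v$ within bounded distance of $((\alpha+c_1h)n,n)$.

As $M\to\infty$, $T(0,v)/n$ converges in probability to $a+\psi(c_1h)$. Lemma 4 therefore gives
$$\psi(c_1h)\le q(h)/m\le h^2q(h).$$
Take $h=\varepsilon/c_1$. ∎
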